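\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
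\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\an}{\mathrm{an}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\AS}{\mathrm{AS}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Mant}{Mant}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\SEll}{SEll}

\begin{document}

\title[Stability of the depth $r$ projector]
{Stability of the depth $r$ Bernstein projector in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

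\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\mathbb{Q}_p$.
Bezrukavnikov, Kazhdan and Varshavsky showed that the projector to representations of
depth $\leq r$ is a stable distribution if $p$ is good for $G$. We remove the hypothesis
on $p$ and strengthen the conclusion: the projector preserves unstable functions and
commutes with transfer to the quasi-split inner form. The main step is a depth
preservation theorem for the cohomology of local shtuka spaces, which we prove by
cutting the Fargues--Fontaine curve along a circle.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\noindent Let $G$ be a reductive group over a finite extension of $\mathbb{Q}_p$, and let
$E_r$ be the invariant distribution which acts by $1$ on irreducible representations of
depth $\leq r$ and by $0$ on the others. Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}
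wrote $E_r$ as an alternating sum over the building, and deduced that $E_r$ is stable if
$r=0$ or if $p$ is good for $G$. The stability of $E_r$ expresses the expectation that
depth is constant on $L$-packets, in a form which does not presuppose that $L$-packets
exist.

For $r>0$ their proof carries $E_r$ to the Lie algebra by a substitute for the logarithm.
It leaves out $p=2$, and also $p=3,5$ for some exceptional groups. At such primes a
substitute need not exist. For example, if $G=SL_2(\mathbb{Q}_2)$ and $r<1$, then the
central element $-1$ lies in every $G_{x,r^+}$, while the Lie algebra has no non-zero
invariant element.

We prove that $E_r$ is stable for all $G$, $p$ and $r$. In fact we show that convolution
with $E_r$ acts on stable orbital integrals, and acts in the same way for all inner forms.
For a large class of groups, including all tamely ramified, simply connected and adjoint
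ones, we also decompose $E_r$ into finer stable projectors, indexed by classes of minimal
$K$-types.

Instead of the Fourier transform we use the Hecke operators of Fargues--Scholze. It is
known from \cite{HKW,Fu1,KV,Ha} that these operators detect the stability of elliptic
characters. The new ingredient is that they preserve depth.

\section{Statement of results}

\begin{Emp}
{\bf Notation.}
(a) Let $F$ be a finite extension of $\mathbb{Q}_p$ with ring of integers $\CO$,
uniformizer $\varpi$ and residue field $\Fq$. Let $F^{\nr}\subseteq F^t$ be its maximal
unramified and maximal tame extensions, and $\breve F$ the completion of $F^{\nr}$.
Absolute values are normalized by $|\varpi|=q^{-1}$.

(b) Let $\G$ be a connected reductive group over $F$, with Lie algebra $\g$ and reduced
building $\CX=\CX(\G)$. Put $G=\G(F)$, and similarly for other groups. The Moy--Prasad
subgroups $G_{x,r}$ and $G_{x,r^+}$ are those of \cite{MP1,MP2} and
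\cite[Section 3]{BKV}. Over extensions of $F$ we index them using the valuation of $F$.

(c) The Bernstein center $Z_G$ acts on $C_c^{\infty}(G)$, and by duality on distributions.
For $r\geq 0$, let $\Pi_r\in Z_G$ be the projector to representations of depth $\leq r$,
and $E_r$ the corresponding distribution. A {\em virtual character} is a finite linear
combination of irreducible characters.
\end{Emp}

\begin{Emp} \label{E:stable}
{\bf Stability and transfer.}
(a) A function $f\in C_c^{\infty}(G)$ is {\em unstable} if its strongly regular stable
orbital integrals vanish, and a distribution is {\em stable} if it kills all such $f$.
An element $z\in Z_G$ is {\em very stable} if it preserves the space of unstable
functions. The distribution attached to $z$ sends $f$ to $(zf^{\vee})(1)$, where
$f^{\vee}(g)=f(g^{-1})$. Since unstable functions vanish at $1$ (see \cite[Section 3]{Ko}),
this distribution is stable when $z$ is very stable.

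(b) Let $\G^*$ be the quasi-split inner form of $\G$. Functions $f\in C_c^{\infty}(G)$ and
$f^*\in C_c^{\infty}(G^*)$ {\em match} if their stable orbital integrals agree at
corresponding strongly regular elements, and those of $f^*$ vanish at the strongly regular
elements which do not come from $G$.
\end{Emp}

Our main result has no hypothesis on $\G$, $p$ or $r$.

\begin{Thm} \label{T:main}
(a) The projector $\Pi_r$ is very stable. In particular, $E_r$ is stable.

(b) If $f$ and $f^*$ match, then $\Pi_r(f)$ and $\Pi_r(f^*)$ match.
\end{Thm}

By (a), the depth $\leq r$ part of a stable virtual character is stable. This has the
following consequence.

\begin{Cor}
Let $\Sigma$ be a finite set of irreducible representations of $G$. Assume that the stable
linear combinations of their characters form a line, spanned by a combination with no zero
coefficient. Then all members of $\Sigma$ have the same depth.
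\end{Cor}

\begin{Emp}
{\bf Weakly induced groups.}
We call $\G$ {\em weakly induced} if, over some finite tame extension of $F$, it has a
Borel subgroup whose maximal torus is induced. Tamely ramified, simply connected and
adjoint groups are weakly induced, and the property passes to inner forms and Levi
subgroups.

For such $\G$ we group the minimal $K$-types of positive depth into {\em classes}, using
association over $F^t$, and add one more class for depth zero (see \ref{E:types}). Each
irreducible representation belongs to exactly one class $c$, and each class has a
projector $\Pi_c\in Z_G$. The projector $\Pi_r$ is a sum of $\Pi_c$'s.
\end{Emp}

\begin{Thm} \label{T:refined}
If $\G$ is weakly induced, then every $\Pi_c$ is very stable.
\end{Thm}

\begin{Emp} \label{E:sht}
{\bf Local shtukas.}
Let $\mu$ be a conjugacy class of cocharacters of $\G$, let $b\in\G(F^{\nr})$ be a decent
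representative of the basic class in $B(\G,\mu)$, and let $\G_b$ be the corresponding inner
form. Fix a prime $\ell\neq p$. Let $\Sht$ be the space of local shtukas of type
$(\G,b,\mu)$ at infinite level over $\mathbb{C}_p$. It carries an action of $G_b\times G$
and a Satake sheaf $\CS_{\mu}$. As in \cite{HKW}, for an irreducible smooth
$\Ql$-representation $\rho$ of $G_b$ we put
\[
R\Gamma(\G,b,\mu)[\rho]=\varinjlim_U\RHom_{G_b}(R\Gamma_c(\Sht/U,\CS_{\mu}),\rho),
\]
where $U$ runs over compact open subgroups of $G$. Its total cohomology is a
representation of $G$ of finite length (see \cite[IX.3]{FS}). We call $\rho$
{\em integral} if it has a model over a finite extension of $\mathbb{Q}_{\ell}$ with a
$G_b$-stable admissible lattice.
\end{Emp}

Both theorems above will be deduced from the next one.

\begin{Thm} \label{T:sht}
Assume that $\G$ is weakly induced and $\rho$ is integral. Then every irreducible
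subquotient of the cohomology of $R\Gamma(\G,b,\mu)[\rho]$ has the same depth as $\rho$.
If $b=1$, it has the same class as $\rho$.
\end{Thm}

\begin{Emp}
{\bf Idea of the proof.}
The Fargues--Fontaine curve is an annulus whose boundary circles are glued by Frobenius.
Given characters $\chi,\chi'$ of Moy--Prasad subgroups $J\subseteq G_b$ and
$J'\subseteq G$, we let the gluing maps of the two bundles of a shtuka vary in loop group
versions $\CJ,\CJ'$ of $J,J'$. This does not change the $(\chi,\chi')$-part of the
cohomology. Now fix the modification $h$ on the annulus. The remaining gluing data carry an
action of $\CJ\cap h\CJ'h^{-1}$. Unless $\chi$ and $\chi'$ are associated over $F^t$, this
group contains a disc on which $\chi/\chi'$ becomes the Artin--Schreier sheaf, and the
cohomology vanishes.
\end{Emp}

\begin{Emp}
{\bf Relation to earlier work.}
(a) The stability of $E_r$ for $r=0$ and for good $p$ is \cite[1.16, 1.23, 1.24]{BKV}.
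For split $\G$, Bhattacharya and Chen \cite{BC} attached elements of $Z_G$ to
Deligne--Lusztig parameters and conjectured that they are stable. In positive depth this
was proved by Bhattacharya and Li \cite{BL}, by the method of \cite{BKV} and under
restrictions on $p$. The parameter of a minimal $K$-type of positive depth depends only on
its class, so Theorem \ref{T:refined} removes these restrictions.

(b) The idea of deriving stability from the character formula of
Hansen--Kaletha--Weinstein \cite{HKW} is due to Fu \cite{Fu1}. It was developed by
Kazhdan--Varshavsky \cite{KV} and by Hansen \cite{Ha}, who proved that excursion operators
are very stable. Section \ref{S:stab} follows their method. One could hope to apply
Hansen's theorem to $\Pi_r$ by computing Fargues--Scholze parameters, as Cotner and Feng
\cite{CF} do on inertia for Yu's representations. For small $p$, however, these do not
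exhaust the supercuspidal representations. Shtukas of depth zero are studied through
integral models in \cite{Fu2}. We use neither parameters nor integral models.

(c) Analytic versions of parahoric and Moy--Prasad subgroups appear in \cite{RTW,Ma}.
Section \ref{S:types} is a variant of the theory of \cite{MP1,MP2}, and projectors for
association classes over $F$ are studied in \cite{MS}. The vanishing theorem of Section
\ref{S:van} is a geometric form of the intertwining argument of Moy and Prasad; compare
\cite{Ya} for algebraic loop groups.
\end{Emp}

\begin{Emp}
{\bf Remarks.}
(a) Unlike \cite{BKV}, we do not treat local fields of positive characteristic, because
the results quoted in Section \ref{S:stab} are stated in characteristic zero. Some of them
have global proofs.

(b) We do not prove the stable center conjecture, which predicts that all stable elements
of $Z_G$ form a subalgebra.
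\end{Emp}

\begin{Emp}
{\bf Plan of the paper.}
Sections \ref{S:ann}--\ref{S:types} contain preparations on annuli, analytic subgroups and
types. Theorem \ref{T:sht} is proved in Section \ref{S:van}, Theorem \ref{T:refined} in
Section \ref{S:stab}, and Theorem \ref{T:main} in Section \ref{S:gen}.
\end{Emp}

\section{Functions on annuli} \label{S:ann}

\noindent This section contains two lemmas on the period rings of Fargues--Fontaine.

\begin{Emp} \label{E:rings}
{\bf The rings $B_a$ and $B_I$} (see \cite[Chapter 1]{FF}, \cite[Chapter 5]{KL},
\cite[II.1--II.2]{FS}).

(a) Let $C_0$ be the tilt of $\mathbb{C}_p$. It is the completed algebraic closure of
$k(\!(\varpi^{\flat})\!)$, where $k=\overline{\mathbb{F}}_q$ and $|\varpi^{\flat}|=q^{-1}$.
All perfectoid spaces and v-stacks will be over $C_0$. For an affinoid perfectoid space
$\Spa(R,R^+)$, with the spectral norm on $R$, and for $\nu>0$, the ring
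$W_{\CO}(R^{\circ})[1/\varpi[\varpi^{\flat}]]$ has the power-multiplicative norm
\[
\Big\|\sum_n[\beta_n]\varpi^n\Big\|_{\nu}=\max_n\|\beta_n\|^{\nu}q^{-n}.
\]
Fix a rational number $a$ with $a<1<qa$, and put $I=[a,qa]$. Let $B_a(R)$ and $B_I(R)$ be
the completions for $\|\cdot\|_a$ and $\max(\|\cdot\|_a,\|\cdot\|_{qa})$. These are
v-sheaves of $\breve F$-algebras. Restriction and Frobenius give two maps
$1,\ph:B_I\to B_a$ which do not increase norms, and $\Ker(\ph-1)=\underline{F}$.

(b) By a {\em finite sum} we mean an element $\sum[\beta_n]\varpi^n$ with finitely many
non-zero terms. Finite sums are dense in both rings. It follows that for $f\in B_a(R)$ the
norm of the fiber of $f$ is a continuous function on the Berkovich spectrum of $R$, with
maximum $\|f\|$.

(c) If $R=C$ is an algebraically closed field, then the norm on $B_a(C)$ is multiplicative.
We call the completed fraction field $K$ of $B_a(C)$ a {\em Gauss field}. For a finite
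extension $E/F$, the ring $B_a(C)\otimes_{\breve F}\breve E$ with its tensor product norm
is the analogous ring for $E$. Hence $K\otimes_{\breve F}\breve E$ is a Gauss field for
$E$, and its absolute value is the tensor product norm.
\end{Emp}

Analytic spaces over valued fields are taken in the sense of Berkovich. The first lemma is
the reason why no wild extensions will appear below.

\begin{Lem} \label{L:tame}
Let $W$ be an open subset of the analytic affine space $\mathbb{A}^N$ over $F$. If $W$ has
a point with values in a Gauss field, then it has an $F^t$-point.
\end{Lem}

\begin{proof}
We move the point several times within $W$. First we may assume that its coordinates are
fractions $f_i/f_0$ with $f_i\in B_a(C)$. Replacing $W$ by its preimage in
$\GG_m\times\mathbb{A}^N$, we may assume that they lie in $B_a(C)$, and then that they are
finite sums $\sum_n[\beta_{i,n}]\varpi^n$.

Let the $\beta_{i,n}$ vary in a large polydisc over $C_0$. By \ref{E:rings}(b), applied to
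the perfection of the polydisc, this defines a continuous map from the polydisc to
$\mathbb{A}^N$. The points whose coordinates are algebraic over $k(\!(\varpi^{\flat})\!)$
are dense in the polydisc. So we may assume that all $\beta_{i,n}$ lie in a finite
extension of $k(\!(\varpi^{\flat})\!)$, which has the form $k(\!(u)\!)$.

The coordinates now lie in the closure of the $F^{\nr}$-algebra generated by the elements
$[u^{\pm1/p^m}]$. So we may assume that they are Laurent polynomials over $F^{\nr}$ in one
element $\zeta=[u^{1/p^m}]$. The norm of $\sum c_j\zeta^j$ is $\max|c_j|\|\zeta\|^j$.
Since $|F^{t\times}|$ is dense in $\mathbb{R}_{>0}$, there are $\zeta_i\in F^t$ whose
absolute values tend to $\|\zeta\|$ and differ from it. For every Laurent polynomial $P$
we have $|P(\zeta_i)|\to\|P(\zeta)\|$. Replacing $\zeta$ by $\zeta_i$ for large $i$, we get
an $F^t$-point of $W$.
\end{proof}

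\begin{Lem} \label{L:lang}
Let $\Spa(R,R^+)$ be strictly totally disconnected. For every $f\in B_a(R)$ there is
$w\in B_I(R)$ with $\ph(w)-w=f$ and $\|w\|\leq\|f\|$.
\end{Lem}

\begin{proof}
The element $f$ is a convergent sum of terms $[\beta]\varpi^n$ of norm $\leq\|f\|$. Since
$\ph$ is $F$-linear, we may assume that $f=[\beta]$. If $\|\beta\|<1$, take
$w=-\sum_{i\geq0}[\beta^{q^i}]$.

For any $\beta$ the equation has a solution $w=\sum[w_m]\varpi^m$ in $W_{\CO}(R)$, because
\'etale covers of $\Spa(R,R^+)$ split. The function $N_n(w)=\max_{m\leq n}\|w_m\|$
satisfies the ultrametric inequality. Hence
$N_n(w)^q=N_n(w+[\beta])\leq\max(N_n(w),\|\beta\|)$, and so
$\|w_m\|\leq\max(1,\|\beta\|^{1/q})$ for all $m$. Thus every such solution lies in $B_I(R)$
and satisfies
\begin{equation} \label{Eq:witt}
\|w\|\leq\max(1,\|\beta\|^a).
\end{equation}
This settles the case $\|\beta\|\geq1$.
\end{proof}

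\begin{Emp} \label{E:AS}
{\bf An Artin--Schreier torsor.}
(a) For $\bullet\in\{a,I\}$, let $Q_{\bullet}$ be the quotient of the sheaf
$\{f\in B_{\bullet}:\|f\|<q\}$ by $\{f\in B_{\bullet}:\|f\|<1\}$. Lemma \ref{L:lang} and
the snake lemma give an exact sequence of v-sheaves
\[
0\to\Fq\to Q_I\xrightarrow{\ \ph-1\ }Q_a\to0.
\]

(b) Let $f=\sum[\beta_n]\varpi^n$ be a finite sum of norm $<q$. Then the fiber of
$Q_I\to Q_a$ over $f$ is the $\Fq$-torsor $\{w_0:w_0^q-w_0=\beta_0\}$.

Indeed, by additivity we may treat each term separately. If $n<0$, then $\|\beta_n\|<1$,
and the series in the proof of Lemma \ref{L:lang} trivializes the torsor. If $n\geq0$, the
elements $\varpi^nw$, where $w$ is a Witt vector with $\ph(w)-w=[\beta_n]$, form a torsor
under $\varpi^n\CO$, and they have norm $<q$ by \eqref{Eq:witt}. For $n>0$ they all have
the same image in $Q_I$. For $n=0$ we get the reduction of this torsor modulo $\varpi$.
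\end{Emp}

\section{Analytic Moy--Prasad subgroups} \label{S:balls}

\noindent In Sections \ref{S:balls}--\ref{S:van} the group $\G$ is weakly induced. Here we
realize its Moy--Prasad subgroups as groups of points of analytic balls.

\begin{Emp} \label{E:balls}
{\bf Balls and charts.}
Let $K$ be a complete valued field containing $F$. For a finite-dimensional normed
$K$-space $V$, let $\DD(V)$ be its analytic open unit ball. We extend the norm to
$V\otimes B$ for every Banach $K$-algebra $B$ with a power-multiplicative norm, and give
$V^*$ the dual norm.

(a) Let $f:\DD(V)\to\DD(V')$ be a morphism with $f(0)=0$. By Cauchy's estimates for its
Taylor series, $df_0$ has norm $\leq1$ and $\|f(v)-df_0(v)\|\leq\|v\|^2$. If $df_0$ is an
isometric isomorphism, then $f$ preserves norms, and it is invertible by successive
approximation.

(b) We call an open subgroup $\GG\subseteq\G_K^{\an}$ a {\em ball} for a norm $N$ on
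$\g\otimes K$ if it has a {\em chart}, that is, an isomorphism
$\la:\GG\to\DD(\g\otimes K,N)$ with $\la(1)=0$ and $d\la_1=\mathrm{Id}$. By (a), the norm
$N$ is determined by $\GG$, the number $\|g\|=N(\la(g))$ is independent of the chart, and
\begin{equation} \label{Eq:add}
N(\la(gg')-\la(g)-\la(g'))\leq\max(\|g\|,\|g'\|)^2.
\end{equation}

(c) Let $K'/K$ be a finite tame Galois extension. If $\GG_{K'}$ is a ball for the
extension of $N$, then $\GG$ is a ball for $N$. Indeed, choose a chart $\la'$ over $K'$
and $\theta\in K'$ with $|\theta|\leq1$ and trace $1$. The sum of the Galois conjugates of
$\theta\la'$ is defined over $K$, takes values in the unit ball, and has differential
$\mathrm{Id}$. It is a chart by (a).
\end{Emp}

\begin{Prop} \label{P:balls}
One can attach to each $y\in\CX$ a norm $\|\cdot\|_y$ on $\g$ and a ball
$\GG_y\subseteq\G^{\an}$ for this norm, compatibly with the action of $G$ and with finite
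tame extensions of $F$, so that the following hold.

(a) For $t>0$ we have $G_{y,t}=\{g\in\GG_y(F):\|g\|_y\leq q^{-t}\}$.

(b) There are finitely many $f_j\in F[\G]$ and $c_j>0$ such that $\GG_y$ is defined by
$\max c_j|f_j|<1$, and $\|g\|_y=\max c_j|f_j(g)|$ on $\GG_y$.

(c) For $X\in\g^*$, the function $y\mapsto\|X\|_y$ is continuous and convex.

(d) Let $K$ be $F$ or a Gauss field, $x,y\in\CX$ and $h\in\G(K)$. Then
$\GG_y\cap h\GG_xh^{-1}\subseteq\G_K^{\an}$ is a ball for the norm
$N_h(Y)=\max(\|Y\|_y,\|\Ad(h)^{-1}Y\|_x)$.
\end{Prop}

\begin{proof}
{\bf Step 1: coordinates.} Choose a finite tame Galois extension $F'/F$ such that
$\G_{F'}$ has a Borel subgroup whose maximal torus $\T$ is induced and splits over a
totally wildly ramified extension of $F'$. A Chevalley--Steinberg system gives
parametrizations of the root groups and an origin in the apartment $\CA$ of $\T$. The big
cell $\Omega\subseteq\G_{F'}$ is the product of $\T$ and the groups $\U_{\al}$, where $\al$
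runs over the non-divisible relative roots. We define an open embedding
$\la:\Omega\to\g\otimes F'$ by the following coordinates on the factors. For $z\in\CA$ we
let $\|\cdot\|_z$ be the maximum of the following norms.
\begin{itemize}
\item On $\T=\prod\Res_{E_i/F'}\GG_m$ we use the coordinates $t_i-1\in E_i$ and their
absolute values.
\item If $2\al$ is not a root, then $\U_{\al}=\Res_{E_{\al}/F'}\GG_a$. We use the
coordinate $u\in E_{\al}$ and the norm $|u|q^{-\al(z)}$.
\item If $2\al$ is a root, then $\U_{\al}$ consists of the pairs $(u,v)\in E_{\al}^2$ with
$v+\bar v=u\bar u$, for a quadratic extension $E_{\al}/E_{2\al}$. Choose
$\theta_{\al}\in E_{\al}$ with $\theta_{\al}+\bar\theta_{\al}=1$ and $|\theta_{\al}|$
minimal. We use the coordinates $u$ and $w=v-\theta_{\al}u\bar u$, which has trace zero,
and the norm $\max(|\theta_{\al}|^{1/2}|u|q^{-\al(z)},|w|q^{-2\al(z)})$.
\end{itemize}
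The image of $\la$ contains the open unit ball. Let $\GG_z$ be its preimage, and for $t>0$
let $\GG_{z,t}$ be the preimage of the closed ball of radius $q^{-t}$.

Let $K'$ be a finite tame extension of $F'$ or a Gauss field for $F'$. Then the algebras
$E_i\otimes_{F'}K'$ and $E_{\al}\otimes_{F'}K'$ are fields, and their absolute values are
the tensor product norms (see \ref{E:rings}(c)). In particular, the decomposition of
$E_{\al}$ into $\theta_{\al}E_{2\al}$ and the trace zero part stays orthogonal over $K'$,
so $|v|=\max(|\theta_{\al}||u|^2,|w|)$. Thus the valued root datum of $\G(K')$
(see \cite[4.2]{BT2}) has the same apartment $\CA$, and the fixer of $z$ in $\U_{\al}(K')$
is the closed unit ball. If $K'/F'$ is finite, then $\GG_{z,t}(K')=\G(K')_{z,t}$ by
\cite[A.5(f) and Lemma A.10]{BKV}.

{\bf Step 2: the group structure.} Let $\Delta\in F'[\G]$ satisfy $\Delta(1)=1$ and
$\Omega=\{\Delta\neq0\}$. Since $\Delta$ is invertible on the open polydisc $\GG_z$, we
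have $|\Delta-1|<1$ there, hence $|\Delta(g)-1|\leq\|\la(g)\|_z$. Let $\la_j$ be the
components of $\la$ in an orthogonal basis. For large $n$ the functions $\Delta-1$ and
$\Delta^n\la_j$ are regular, and they have the property stated in (b).

The supremum of an analytic function on a closed polydisc, of any radii, equals its
supremum on $F^t$-points. Together with (b), this shows:
\begin{quote}
a morphism from a closed polydisc over $F'$ to $\G_{F'}^{\an}$ which sends $F^t$-points
into $\G(F^t)_{z,t}$ factors through $\GG_{z,t}$.
\end{quote}
Applied to multiplication and inversion, this principle shows that $\GG_{z,t}$ and
$\GG_z=\bigcup_t\GG_{z,t}$ are subgroups. It also shows that they depend only on the point
$z\in\CX(\G_{F'})$, equivariantly for $\G(F')$ and $\Gal(F'/F)$. Applied to conjugation,
it shows that they are normalized by the analytic closed unit ball of each $\U_{\al}$.
Assertion (c) over $F'$ is clear on each apartment, and the construction is compatible
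with enlarging $F'$.

{\bf Step 3: descent.} For $y\in\CX$, the group $\GG_y$ and its norm are Galois invariant.
Since $F'/F$ is tame, it has an orthogonal basis $e_i$ whose dual basis for the trace form
satisfies $|e_i||e_i^*|=1$. The identity $Y=\sum e_i\Tr(e_i^*Y)$ shows that $\|\cdot\|_y$
is extended from $\g$. Applied to the $f_j$, the same identity gives (b) over $F$. By
\ref{E:balls}(c), $\GG_y$ is a ball over $F$. Assertion (a) follows from Step 1 and the
tame descent $G_{y,t}=G\cap\G(F')_{y,t}$ (see \cite[Section 12.9]{KP}).

{\bf Step 4: intersections.} By \ref{E:balls}(c), it suffices to prove (d) over $K'=KF'$.
Choose $\T$ so that $x,y\in\CA$. The Bruhat--Tits decomposition \cite[7.3.4]{BT1}, which
holds for non-discrete valuations too, gives $h=gng'$. Here $n\in\G(K')$ normalizes $\T$,
while $g$ and $g'$ are products of elements of root groups which fix $y$ and $x$,
respectively. By Steps 1 and 2, $g$ normalizes $\GG_y$ and $g'$ normalizes $\GG_x$.

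We have $n\GG_xn^{-1}=\GG_{n(x)}$. For $n\in\T(K')$ this is visible in coordinates, for
$n\in\G(F')$ it was shown in Step 2, and every $n$ is a product of two such elements.
Therefore
\[
\GG_y\cap h\GG_xh^{-1}=g(\GG_y\cap\GG_{n(x)})g^{-1}.
\]
The single map $\la$ is a chart for both $\GG_y$ and $\GG_{n(x)}$. So their intersection is
a ball for the maximum of the two norms. Conjugating by $g$, we get (d).
\end{proof}

\begin{Emp}
{\bf Notation.}
We fix a chart $\la_y$ of $\GG_y$ over $F$ for each $y\in\CX$. Let $\la$ be a chart of
$\GG_y\cap h\GG_xh^{-1}$, and let $g=\la^{-1}(Y)$. By \ref{E:balls}(a), we have
\begin{equation} \label{Eq:charts}
\begin{aligned}
\|\la_y(g)-Y\|_y&\leq N_h(Y)^2,\\
\|\la_x(h^{-1}gh)-\Ad(h)^{-1}Y\|_x&\leq N_h(Y)^2.
\end{aligned}
\end{equation}
In particular, $N_h(Y)=\max(\|g\|_y,\|h^{-1}gh\|_x)$.
\end{Emp}

\section{Types and their classes} \label{S:types}

\noindent We need the theory of minimal $K$-types with both complex and modular
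coefficients, so we include the arguments. Let $\La$ be a field with a non-trivial
character $\psi:\Fq\to\La^{\times}$, which we also view as a character of $\CO$.

\begin{Emp} \label{E:data}
{\bf Data.}
(a) A {\em datum of level $s>0$} is a triple $(y,s,X)$ with $y\in\CX$, $X\in\g^*$ and
$\|X\|_y\leq q^s$. By \eqref{Eq:add}, the formula $\chi_X(g)=\psi(\lan X,\la_y(g)\ran)$
defines a character of $G_{y,s}/G_{y,s^+}$. It is independent of the chart, and every
character of this group has this form. We call the datum {\em degenerate} if
$\|X\|_z<q^s$ for some $z\in\CX$.

(b) Data $(y,s,X)$ and $(x,s,X')$ are {\em stably associated} if there are $h\in\G(F^t)$
and $Z\in\g^*\otimes F^t$ such that
\begin{equation} \label{Eq:assoc}
\|Z-X\|_y<q^s\quad\text{and}\quad\|\Ad(h)^{-1}Z-X'\|_x<q^s.
\end{equation}

(c) The groups $\G_b$ and $\G$ are identified over a finite unramified extension of $F$,
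and this extension has the same Gauss fields as $F$. So (b) makes sense when the first
datum is for $\G_b$ and the second is for $\G$. For Gauss fields, Proposition
\ref{P:balls}(d) and Lemma \ref{L:norm} below apply to such pairs as well.
\end{Emp}

\begin{Lem} \label{L:deg}
(a) A datum $(y,s,X)$ which is stably associated to some $(x,s,0)$, for the same group or
as in \ref{E:data}(c), is degenerate.

(b) If $(y,s,X)$ is degenerate, then $G_{z,s}\subseteq\Ker\chi_X$ for some $z\in\CX$.
\end{Lem}

\begin{proof}
(a) Let $h$ and $Z$ be defined over a finite tame Galois extension $F'$. We have
$\|Z\|_y\leq q^s$ and $\|Z\|_{h(x)}<q^s$. By Proposition \ref{P:balls}(c), a point
$z'\in(y,h(x)]$ close to $y$ satisfies $\|Z\|_{z'}<q^s$ and $\|Z-X\|_{z'}<q^s$, hence
$\|X\|_{z'}<q^s$. The set of $z\in\CX(\G_{F'})$ with $\|X\|_z\leq\|X\|_{z'}$ is closed,
convex and Galois stable, so it contains a Galois fixed point. This point lies in $\CX$,
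because $F'/F$ is tame (see \cite[Section 12.9]{KP}).

(b) By convexity, we can find $z$ with $\|X\|_z<q^s$ so close to $y$ that
$G_{z,s}\subseteq G_{y,s}$. Let $\la$ be a chart of $\GG_y\cap\GG_z$, and let
$g\in G_{z,s}$. By \eqref{Eq:charts}, we have $\|\la(g)\|_z\leq q^{-s}$ and
$\chi_X(g)=\psi(\lan X,\la(g)\ran)=1$.
\end{proof}

\begin{Lem} \label{L:norm}
Assume that $(y,s,X)$ and $(x,s,X')$ are not stably associated. Let $K$ be $F$ or a Gauss
field, and let $h\in\G(K)$. Then the linear form $X-\Ad(h)X'$ has norm exactly $q^s$ with
respect to $N_h$.
\end{Lem}

\begin{proof}
The norm is at most $q^s$. Suppose that it is smaller. The diagonal embeds
$(\g\otimes K,N_h)$ isometrically in the sum of two copies of $\g\otimes K$, carrying the
two norms whose maximum is $N_h$. A linear form extends to this sum with an arbitrarily
small increase of norm. Hence $X-\Ad(h)X'=W_1+W_2$ with $\|W_1\|_y<q^s$ and
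$\|\Ad(h)^{-1}W_2\|_x<q^s$. Thus $(h,X-W_1)$ is a $K$-point of the open subset of
$(\G\times\g^*)^{\an}$ defined by \eqref{Eq:assoc}.

For $K=F$ this contradicts the assumption. For a Gauss field, let $F'$ and $\Omega$ be as
in the proof of Proposition \ref{P:balls}. The $\G(F')$-translates of $\Omega$ cover
$\G_{F'}$, and each of them is open in an affine space. So Lemma \ref{L:tame}, applied over
$F'$, gives a solution of \eqref{Eq:assoc} over $F^t$, which is again a contradiction.
\end{proof}

\begin{Emp} \label{E:types}
{\bf Types and classes.}
(a) A {\em type of level $0$} is a pair $(G_{y,0^+},1)$. A {\em type of level $s>0$} is a
pair $(G_{y,s},\chi_X)$ together with a non-degenerate datum $(y,s,X)$ which defines it.
The types of level $0$ form one {\em class}. The other classes are those of the equivalence
relation on non-degenerate data generated by stable association. The set of classes does
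not depend on $\La$.

(b) We call two types {\em disjoint} if they have different levels, or have the same
positive level and are not stably associated. Types in different classes are disjoint.

(c) Suppose that two types have levels $s>s'$. The restriction of the second one to its
subgroup $G_{x,s}$ is given by the datum $(x,s,0)$. So by Lemma \ref{L:deg}(a), any two
disjoint types are given, after shrinking one of the two groups if necessary, by data of
the same level which are not stably associated.
\end{Emp}

\begin{Prop} \label{P:dec}
Every smooth $\La$-representation $V$ of $G$ is the direct sum of the subrepresentations
$V_c$, where $V_c$ is generated by the $(J,\chi)$-isotypic vectors for all types $(J,\chi)$
in the class $c$. The summand $V_c$ contains no type of another class. If $V=V_c$ is
irreducible, then its depth is the level of $c$.
\end{Prop}

\begin{proof}
Let $V\neq0$, and let $s$ be the least number such that $V^{G_{y,s^+}}\neq0$ for some $y$.
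It exists because $y$ can be taken in a closed chamber, and
$G_{y,s^+}\subseteq G_{y',s'^+}$ for $(y',s')$ close to $(y,s)$. If $s>0$, then $V$
contains a character $\chi_X$ of $G_{y,s}$, and $(y,s,X)$ is non-degenerate by Lemma
\ref{L:deg}(b). In all cases $V$ contains a type of level $s$. The compactly induced
representations $\ind_J^G\chi$ are projective, since $J$ is pro-$p$. Hence $V/\sum V_c$
contains no type, and so $V=\sum V_c$.

It remains to show that there is no non-zero map between $\ind_J^G\chi$ and
$\ind_{J'}^G\chi'$ for disjoint types. Such a map gives $h\in G$ with
$\chi(g)=\chi'(h^{-1}gh)$ for all $g\in J\cap hJ'h^{-1}$. Pass to data as in
\ref{E:types}(c). The norm $N_h$ has an orthogonal basis over $F$, so Lemma \ref{L:norm}
gives $Y\in\g$ with $N_h(Y)\leq q^{-s}$ and $\psi(\lan X-\Ad(h)X',Y\ran)\neq1$. By
\eqref{Eq:charts}, the element $g=\la^{-1}(Y)$ violates the equality.
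\end{proof}

For $\La=\mathbb{C}$ we denote by $\Pi_c\in Z_G$ the projection to $V_c$. Then $\Pi_r$ is
the sum of the $\Pi_c$ of level $\leq r$, and only finitely many terms are non-zero on any
given vector.

\begin{Lem} \label{L:ind}
Let $P=MN$ be a parabolic subgroup of $G$, and $\sigma$ an irreducible complex
representation of $M$. All constituents of $\Ind_P^G\sigma$ lie in one class. It depends
only on the class of $\sigma$, and has the same level.
\end{Lem}

\begin{proof}
Since $Z_G$ acts on $\Ind_P^G\sigma$ by scalars, it is enough to find one type in it. Let
$\CX_M\subseteq\CX$ be the union of the apartments of the maximal split tori of $M$.
Suppose that $\sigma$ contains the type given by $(y,s,X)$. Lift $y$ to $\CX_M$, and extend
$X$ by zero using the decomposition $\g=\mathfrak{n}^-\oplus\mathfrak{m}\oplus\mathfrak{n}$.
By construction, this decomposition is orthogonal for $\|\cdot\|_y$, and the restriction of
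$\chi_X$ to $P\cap G_{y,s}$ is inflated from the given character of $M_{y,s}$. So
$\Ind_P^G\sigma$ has a non-zero $\chi_X$-isotypic vector supported on $PG_{y,s}$.

Every $z\in\CX$ has the form $n(z_0)$ with $n\in N$ and $z_0\in\CX_M$. The forms
$\Ad(n)^{-1}X$ and $X$ agree on $\mathfrak{m}$, so
$\|X\|_z\geq\|X|_{\mathfrak{m}}\|_{z_0}\geq q^s$. Thus $(y,s,X)$ is non-degenerate for
$\G$. Finally, a solution of \eqref{Eq:assoc} for $M$ gives one for $G$. The case of level
$0$ is treated in the same way, with the trivial character of $G_{y,0^+}$.
\end{proof}

\section{The vanishing theorem} \label{S:van}

\noindent The goal of this section is Theorem \ref{T:sht}. Now $\La$ is a finite field of
characteristic $\ell\neq p$ with a character $\psi$ as above. Cohomology of small v-stacks
is taken in the v-topology, as in \cite{Sch}.

\begin{Emp}
{\bf Shtukas on an annulus.}
The Fargues--Fontaine curve over $\Spa(R,R^+)$ is obtained from the annulus with ring of
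functions $B_I(R)$ by identifying its boundary circles through $\ph$ (see
\cite[II.1]{FS}). The untilt over $\mathbb{C}_p$ is the divisor of
$\xi=\varpi-[\varpi^{\flat}]$, which does not meet these circles.

Let $\Hck=[L^+\G\backslash L\G/L^+\G]$ be the local Hecke stack at this divisor. Let
$H\subseteq\G(B_I[1/\xi])$ be the preimage of the closed substack of $\Hck$ which supports
$\CS_{\mu}$. Then
\[
\Sht=\{h\in H:\ b\,\ph(h)=h\text{ in }\G(B_a)\},
\]
and $(\gamma,\gamma')\in G_b\times G$ acts by $h\mapsto\gamma h\gamma'^{-1}$.
\end{Emp}

\begin{Thm} \label{T:van}
Let $(J,\chi)$ and $(J',\chi')$ be disjoint types for $\G_b$ and $\G$, and let $\CL$ be the
local system on $[\Sht/J\times J']$ defined by $\chi\boxtimes\chi'^{-1}$. Then for every
bounded complex $\CS$ of \'etale $\La$-sheaves on $\Hck$ we have
\[
R\Gamma([\Sht/J\times J'],\CS\otimes\CL)=0.
\]
\end{Thm}

\begin{Emp} \label{E:loop}
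{\bf Loop groups.}
(a) The groups $J$ and $J'$ are pro-$p$, so the cohomology in question is a direct summand
of the one for smaller open subgroups. By \ref{E:types}(c), we may therefore assume that
the two characters are given by data $(y,s,X)$ and $(x,s,X')$ which are not stably
associated.

(b) Choose $\delta>q^{-s}$ so close to $q^{-s}$ that $q^s\delta<q$ and $q^s\delta^2<1$, and
that the $F$-points of norm $<\delta$ in $\GG_y$ and $\GG_x$ are $J$ and $J'$. For
$\bullet\in\{a,I\}$ consider the v-sheaves of groups
\[
\CJ_{\bullet}=\{g\in\GG_y(B_{\bullet}):\|g\|_y<\delta\},\qquad
\CJ'_{\bullet}=\{g\in\GG_x(B_{\bullet}):\|g\|_x<\delta\}.
\]
Frobenius gives maps $\ph_b:\CJ_I\to\CJ_a$ and $\ph:\CJ'_I\to\CJ'_a$, where
$\ph_b(j)=b\ph(j)b^{-1}$.

(c) By \eqref{Eq:add}, the formulas $\kappa(g)=\lan X,\la_y(g)\ran$ and
$\kappa'(g)=\lan X',\la_x(g)\ran$ define homomorphisms $\CJ_{\bullet}\to Q_{\bullet}$ and
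$\CJ'_{\bullet}\to Q_{\bullet}$. They commute with restriction and with Frobenius, since
the charts and the linear forms are defined over $F$.

(d) Let $\CE$ be the rank one local system on $Q_a$ obtained from the torsor of \ref{E:AS}
and $\psi$. Its pullback under addition is $\CE\boxtimes\CE$. Let $\BB$ be the perfectoid
closed unit disc with coordinate $\tau$, and let $\AS$ be the local system on $\BB$
obtained from the torsor $w^q-w=\tau$ and $\psi$.
\end{Emp}

\begin{Emp} \label{E:homotopy}
{\bf Homotopy invariance.}
Let $\CF$ be a bounded \'etale complex on a small v-stack $W$. The projection
$f:W\times\BB\to W$ is cohomologically smooth and satisfies $Rf_!Rf^!\La=\La$ (see
\cite[Section 24]{Sch}). Hence $Rf_*f^*\CF=\CF$, and
\begin{equation} \label{Eq:hom}
R\Gamma(W\times\BB,f^*\CF)=R\Gamma(W,\CF),\qquad R\Gamma(W\times\BB,\CF\boxtimes\AS)=0.
\end{equation}
The second equality follows from the first, because the Artin--Schreier cover of $\BB$ is
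again isomorphic to $\BB$.
\end{Emp}

The heart of the proof is the following lemma.

\begin{Lem} \label{L:disc}
Let $S=\Spa(R,R^+)$ be strictly totally disconnected, and let $h\in\G(B_a(R))$. Then there
is $v\in\CJ_a(S\times\BB)$ such that $h^{-1}vh\in\CJ'_a(S\times\BB)$, and the pullback of
$\CE$ under $\kappa(v)-\kappa'(h^{-1}vh)$ is isomorphic to $\AS$.
\end{Lem}

\begin{proof}
By \ref{E:AS}(b), it suffices to find a polynomial $P$ with coefficients in
$\g\otimes B_a(R)$ and a finite sum $f=\sum[\beta_n]\varpi^n$ with $\beta_0=1$ such that,
for $v=\la_y^{-1}(P([\tau]))$,
\begin{equation} \label{Eq:disc}
\begin{gathered}
\|f\|<q,\qquad\|P([\tau])\|_y<\delta,\qquad\|h^{-1}vh\|_x<\delta,\\
\|\lan X,\la_y(v)\ran-\lan X',\la_x(h^{-1}vh)\ran-f[\tau]\|<1.
\end{gathered}
\end{equation}

Assume first that $R=C$ is an algebraically closed field, and let $K$ be its Gauss field.
By Lemma \ref{L:norm}, there is $Y\in\g\otimes K$ with $N_h(Y)<\delta$ and
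$\lan X-\Ad(h)X',Y\ran=1$. Let $\la$ be a chart of $\GG_y\cap h\GG_xh^{-1}$, and consider
the point $\gamma=\la^{-1}(\zeta Y)$ with values in the Tate algebra $K\lan\zeta\ran$. By
\eqref{Eq:charts} and the inequality $q^s\delta^2<1$, we have
\begin{equation} \label{Eq:gamma}
\begin{gathered}
\|\gamma\|_y<\delta,\qquad\|h^{-1}\gamma h\|_x<\delta,\\
\|\lan X,\la_y(\gamma)\ran-\lan X',\la_x(h^{-1}\gamma h)\ran-\zeta\|<1.
\end{gathered}
\end{equation}
These inequalities survive a small change of the series $\la_y(\gamma)$, which has no
constant term. So we may assume that $\la_y(\gamma)=f^{-1}\sum_{n=1}^mY_n\zeta^n$, where
$Y_n\in\g\otimes B_a(C)$ and $f$ is a non-zero finite sum. A term of $f$ of maximal norm is
a unit of $B_a(C)$. Dividing $f$ and the $Y_n$ by it, we arrange that $\|f\|=1$ and
$\beta_0=1$.

Now substitute $f\zeta$ for $\zeta$ in \eqref{Eq:gamma}. This does not increase norms, and
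it turns $\la_y(\gamma)$ into the polynomial $P(\zeta)=\sum f^{n-1}Y_n\zeta^n$, which has no
denominators. The ring $B_a(C)\lan\zeta\ran$ embeds isometrically in $K\lan\zeta\ran$. So
by Proposition \ref{P:balls}(b), the resulting inequalities hold over
$B_a(C)\lan\zeta\ran$. Substituting $[\tau]$ for $\zeta$, we get \eqref{Eq:disc}.

In general, the Berkovich spectrum of $R$ is profinite, and its residue fields are
algebraically closed. Fix a point with residue field $C$, and construct $P$ and $f$ over
$C$. The conditions \eqref{Eq:disc} survive small changes of the coefficients of $P$ and of
the $\beta_n$ with $n\neq0$. Since $R\to C$ and $B_a(R)\to B_a(C)$ have dense images, we
may assume that $P$ and $f$ are defined over $R$. By \ref{E:rings}(b), Proposition
\ref{P:balls}(b) and the compactness of the spectrum of $R\lan\tau^{1/p^{\infty}}\ran$, the
inequalities \eqref{Eq:disc} extend, one after another, to an open and closed neighborhood
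of the point. Finally, $S$ is a finite disjoint union of such subsets.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:van}]
{\bf Step 1.} The map $\CJ_I\to\CJ_a$, $j\mapsto j^{-1}\ph_b(j)$, is a $J$-torsor, and the
local system which it attaches to $\chi$ is $\kappa^*\CE$. The same holds for $J'$.

Let $u\in\CJ_a(S)$, with $S$ strictly totally disconnected. Apply Lemma \ref{L:lang} to the
coordinates of $\la_y(u)$ in an orthogonal $F$-basis of the Lie algebra of $\G_b$. We get
$Y$ with $\ph_b(Y)-Y=\la_y(u)$ and $\|Y\|_y\leq\|u\|_y$. Put $j_1=\la_y^{-1}(Y)$. By
\eqref{Eq:add}, the element $u_1=j_1u\ph_b(j_1)^{-1}$ has norm $\leq\|u\|_y^2$. Iterating,
we get a convergent product $j=\cdots j_2j_1$ with $j^{-1}\ph_b(j)=u$.

Two solutions differ on the left by a $\ph_b$-invariant element of $\CJ_I$. Since
$\Ker(\ph-1)=\underline{F}$, such elements form the sheaf $\underline{J}$. Finally,
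$\kappa$ maps our torsor to the torsor $Q_I\to Q_a$, and $\chi=\psi\circ\kappa$ on $J$.

{\bf Step 2.} We replace $[\Sht/J\times J']$ by the v-sheaf
\[
W=\{(h,u,u')\in H\times\CJ_a\times\CJ'_a:\ u\,b\,\ph(h)=h\,u'\}.
\]
By Step 1, the map
\[
\Sht\times\CJ_I\times\CJ'_I\to W,\quad
(h_0,j,j')\mapsto(j^{-1}h_0j',\ j^{-1}\ph_b(j),\ j'^{-1}\ph(j')),
\]
is a torsor for the diagonal action of $J\times J'$. So we get a map
$W\to[\Sht/J\times J']$, which is v-locally a projection with fiber $\CJ_I\times\CJ'_I$.
This fiber is contracted to a point by the $\BB$-homotopy which multiplies $\la_y(j)$ and
$\la_x(j')$ by $[\tau]$. By \eqref{Eq:hom} and v-descent, pullback to $W$ induces an
isomorphism on cohomology. It remains to show that $R\Gamma(W,\CF)=0$, where $\CF$ is the
pullback of $\CS\otimes\CL$.

The elements $j$ and $j'$ are regular along $\xi=0$, so they identify the images of $h_0$
and $j^{-1}h_0j'$ in $\Hck$. Hence the pullback of $\CS$ to $W$ comes from $H$, through the
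projection $\pi(h,u,u')=h$. By Step 1, the pullback of $\CL$ is the pullback of $\CE$ under
$\kappa(u)-\kappa'(u')$.

{\bf Step 3.} We have $R\pi_*\CF=0$ on the v-site of $H$.

It suffices to show that $R\Gamma(W_S,\CF)=0$ for every strictly totally disconnected $S$
and every $h\in H(S)$, where $W_S=W\times_HS$. Apply Lemma \ref{L:disc} to the restriction
of $h$ to $B_a$. The formula
\[
(u,u',\tau)\mapsto(vu,\ h^{-1}vh\,u',\ \tau)
\]
defines an automorphism of $W_S\times\BB$ over $S\times\BB$. Since $\kappa$ and $\kappa'$
are homomorphisms and $\CE$ is additive, it pulls $\CF\boxtimes\La$ back to
$\CF\boxtimes\AS$. By \eqref{Eq:hom}, we conclude that
\[
R\Gamma(W_S,\CF)=R\Gamma(W_S\times\BB,\CF\boxtimes\La)
\cong R\Gamma(W_S\times\BB,\CF\boxtimes\AS)=0.\qedhere
\]
\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:sht}]
Let $\rho_0$ be an admissible lattice for $\rho$ over the ring of integers $\La_0$ of a
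large finite extension of $\mathbb{Q}_{\ell}$, and let $\La$ be the residue field. Let
$(J',\chi')$ be a type contained in an irreducible subquotient of the cohomology, and put
$U=\Ker\chi'$. Since $J'$ is pro-$p$, the $\chi'$-isotypic part of
$R\Gamma(\G,b,\mu)[\rho]$ is non-zero. It equals $\RHom_{G_b}(M,\rho)$ for an isotypic
summand $M$ of $R\Gamma_c(\Sht/U,\CS_{\mu})\otimes\La_0$.

By \cite[IX.3]{FS}, $M$ is a compact object of the derived category of smooth
$\La_0$-representations of $G_b$. Hence $\RHom_{G_b}(M,\rho_0)$ is a perfect complex, and
its formation commutes with extension of scalars. By Nakayama's lemma,
$\RHom_{G_b}(M\otimes^L\La,\rho_0\otimes\La)\neq0$. The representations $\rho$ and
$\rho_0\otimes\La$ contain the same types. So by Proposition \ref{P:dec}, the cohomology of
$M\otimes^L\La$ contains a type $(J,\chi)$ from the class of $\rho$, that is,
$\RHom_J(M\otimes^L\La,\chi)\neq0$.

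The period map from $\Sht/U$ to the affine Grassmannian is \'etale and $G_b$-equivariant.
The Verdier dual $\CS$ of $\CS_{\mu}\otimes\La$ on the Grassmannian again comes from a
bounded complex on $\Hck$ (see \cite[VI.6--VI.7]{FS}). Thus Verdier duality gives
\[
\RHom_J(M\otimes^L\La,\chi)=R\Gamma([\Sht/J\times J'],\CS\otimes\CL).
\]
By Theorem \ref{T:van}, the two types are not disjoint. So they have the same level, and
for $b=1$ the same class.
\end{proof}
\end{Emp}

\section{Stability for weakly induced groups} \label{S:stab}

\noindent Here we prove Theorem \ref{T:refined} and a special case of Theorem
\ref{T:main}. The facts collected in \ref{E:arthur}--\ref{E:hkw} hold for every $\G$.

\begin{Emp} \label{E:arthur}
{\bf Results from harmonic analysis.}
A virtual character is stable if and only if it is constant on strongly regular stable
classes. For a stable virtual character $\Theta^*$ of $G^*$, let $t(\Theta^*)$ be the
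function $g\mapsto\Theta^*(g^*)$ on the strongly regular elements of $G$, where $g^*$
corresponds to $g$. Let $G^{\mathrm{ell}}$ be the set of strongly regular elliptic
elements. Let $\Ell(G)$ be the span of Arthur's elliptic tempered characters, and
$\SEll(G)$ its subspace of stable elements.

(a) A virtual character vanishes on $G^{\mathrm{ell}}$ if and only if it is a linear
combination of characters induced from proper parabolic subgroups
\cite[Theorem A]{Ka}. Hence $Z_G$ preserves the space of such virtual characters.

(b) Each elliptic tempered character is a combination of the constituents of one
representation induced from a discrete series. So $Z_G$ preserves $\Ell(G)$. Restriction to
$G^{\mathrm{ell}}$ is injective on $\Ell(G)$. See \cite{Ar1}.

(c) An element of $\Ell(G)$ which is constant on the stable classes in $G^{\mathrm{ell}}$
is stable. The characters induced from the spaces $\SEll(M)$, where $M$ runs over Levi
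subgroups, are stable, and a function killed by all of them is unstable.

(d) The map $t$ sends $\SEll(G^*)$ to $\SEll(G)$. It commutes with induction, and kills
characters induced from Levi subgroups which do not transfer to $G$. Every
$f\in C_c^{\infty}(G)$ has a matching function $f^*$.

Assertions (c) and (d) are due to Arthur \cite[Theorems 6.1 and 6.2]{Ar2} and Waldspurger
\cite{Wa}; see also \cite[Chapter XI]{MW} and \cite[Section 3.2]{Va}.
\end{Emp}

\begin{Emp} \label{E:crit}
{\bf Criteria.}
(a) By \ref{E:arthur}(c), an element of $Z_G$ is very stable if it sends all characters
induced from the spaces $\SEll(M)$ to stable virtual characters.

(b) We call a pair $(z,z^*)\in Z_G\times Z_{G^*}$ {\em compatible} if it sends matching
functions to matching functions. Compatible pairs form an algebra. We say that virtual
characters $\Theta$ and $\Theta^*$ {\em correspond} if $\Theta^*$ is stable and
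$\Theta=t(\Theta^*)$. By the Weyl integration formula and the existence of matching
functions, this is equivalent to $\Theta(f)=\Theta^*(f^*)$ for all matching $f,f^*$. So a
compatible pair sends corresponding characters to corresponding characters.

(c) Conversely, by \ref{E:arthur}(c),(d), functions $f$ and $f^*$ match as soon as
$t(\Theta^*)(f)=\Theta^*(f^*)$ for all $\Theta^*$ induced from the spaces $\SEll(M^*)$.
Hence $(z,z^*)$ is compatible if $z(t(\Theta^*))$ and $z^*(\Theta^*)$ correspond for all
such $\Theta^*$.
\end{Emp}

\begin{Emp} \label{E:hkw}
{\bf The character formula.}
Identify $\Ql$ with $\mathbb{C}$. The Euler characteristic of $R\Gamma(\G,b,\mu)[\rho]$
defines a linear map $\Mant_{b,\mu}$ from virtual characters of $G_b$ to those of $G$. Let
$V_{\mu}$ be the representation of the dual group with highest weight $\mu$, and $d_{\mu}$
the dimension of the Schubert variety. By \cite[Theorem 6.5.2]{HKW}, for
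$g\in G^{\mathrm{ell}}$ with centralizer $\T$ we have
\begin{equation} \label{Eq:hkw}
\Mant_{b,\mu}(\Theta)(g)=(-1)^{d_{\mu}}\sum_{\nu\in X_*(\T)}\dim V_{\mu}[\nu]\cdot\Theta(g_{\nu}).
\end{equation}
Here $g_{\nu}\in G_b$ is the element, unique up to conjugacy, which is stably conjugate to
$g$ and whose invariant in $B(\T)=X_*(\T)_{\Gal(\overline F/F)}$ is the class of $\nu$.
\end{Emp}

\begin{Lem} \label{L:comm}
Let $\G$ be weakly induced, and let $\Theta$ be a virtual character of $G_b$. There are a
prime $\ell\neq p$ and an isomorphism $\mathbb{C}\cong\Ql$ for which
$\Pi_r\Mant_{b,\mu}(\Theta)=\Mant_{b,\mu}(\Pi_r\Theta)$. If $b=1$, the same holds for every
$\Pi_c$.
\end{Lem}

\begin{proof}
By Theorem \ref{T:sht}, it suffices to make the finitely many representations occurring in
$\Theta$ integral. Each of them is a subquotient of some $\Ind(\sigma\otimes\omega)$, where
$\sigma$ is supercuspidal with central character of finite order, and $\omega$ is an
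unramified character. The representation $\sigma$ is integral for every choice of the
isomorphism, and integrality is preserved by induction and by passing to subquotients (see
\cite[I.9 and II.4]{Vi}). The values of the $\omega$'s and $q^{\pm1/2}$ generate a finitely
generated subring of $\mathbb{C}$. By Noether normalization, it embeds in
$\overline{\mathbb{Z}}_{\ell}$ for almost all $\ell$, and the embedding extends to an
isomorphism $\mathbb{C}\cong\Ql$.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:refined}]
By Lemma \ref{L:ind}, induction from a Levi subgroup $M$ intertwines $\Pi_c$ with a sum of
projectors of the same kind for $M$. Since Levi subgroups are weakly induced,
\ref{E:crit}(a) reduces us to showing that $\Pi_c$ preserves $\SEll(G)$.

Take $b=1$, and let $\mu$ be the sum of the positive coroots. Then $d_{\mu}$ is even, and
every coroot is a weight of $V_{\mu}$. For $g\in G^{\mathrm{ell}}$, the conjugacy classes
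in the stable class of $g$ form a torsor under the finite group
$\Ker(H^1(F,\T)\to H^1(F,\G))$, which is the image of the coroot lattice in $B(\T)$. On
this torsor, \eqref{Eq:hkw} is convolution with a non-negative measure of total mass
$\dim V_{\mu}$ whose support generates the group. Therefore a virtual character $\Theta$ is
constant on the stable classes in $G^{\mathrm{ell}}$ if and only if
\[
\Mant_{1,\mu}(\Theta)-\dim V_{\mu}\cdot\Theta\quad\text{vanishes on }G^{\mathrm{ell}}.
\]
By \ref{E:arthur}(a) and Lemma \ref{L:comm}, this condition passes from $\Theta$ to
$\Pi_c\Theta$. If $\Theta\in\SEll(G)$, then $\Pi_c\Theta\in\SEll(G)$ by
\ref{E:arthur}(b),(c).
\end{proof}
\end{Emp}

\begin{Prop} \label{P:inner}
If $\G$ is weakly induced and has connected center, then the pair
$(\Pi_r,\Pi_r)\in Z_G\times Z_{G^*}$ is compatible.
\end{Prop}

\begin{proof}
The hypotheses pass to Levi subgroups, and $\Pi_r$ commutes with induction by Lemma
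\ref{L:ind}. By Theorem \ref{T:refined} and \ref{E:arthur}(b), $\Pi_r$ preserves $\SEll(G)$
and $\SEll(G^*)$. So by \ref{E:crit}(c) and \ref{E:arthur}(d), it suffices to show that
$\Pi_r\Theta=t(\Pi_r\Theta^*)$ for $\Theta^*\in\SEll(G^*)$ and $\Theta=t(\Theta^*)$. Both
sides lie in $\Ell(G)$, so we may compare them on elliptic elements.

Since the center is connected, $\G=\G^*_b$ for some basic $b$. Choose $\mu$ with
$b\in B(\G^*,\mu)$, and put $m=(-1)^{d_{\mu}}\dim V_{\mu}$. By \eqref{Eq:hkw} for $\G^*$,
every stable virtual character $\Theta'$ of $G$ satisfies
$\Mant_{b,\mu}(\Theta')(g^*)=m\Theta'(g)$ for $g\in G^{\mathrm{ell}}$. Thus
$\Mant_{b,\mu}(\Theta)-m\Theta^*$ vanishes on elliptic elements. By \ref{E:arthur}(a) and
Lemma \ref{L:comm}, so does $\Mant_{b,\mu}(\Pi_r\Theta)-m\Pi_r\Theta^*$. Taking
$\Theta'=\Pi_r\Theta$, we get $(\Pi_r\Theta)(g)=(\Pi_r\Theta^*)(g^*)$.
\end{proof}

\section{The general case} \label{S:gen}

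\noindent Now $\G$ is arbitrary. Isogenies of degree divisible by $p$ can change depth, so
the reduction to Proposition \ref{P:inner} has to take twists by characters into account.

\begin{Emp}
{\bf Auxiliary groups.}
Let $\G^{\scn}$ be the simply connected cover of the derived group, and let $\T^{\scn}$ be
the maximal torus of a Borel subgroup of its quasi-split inner form. This is an induced
torus containing the center $\mathbf{Z}$ of $\G^{\scn}$, and
$\T^{\ad}=\T^{\scn}/\mathbf{Z}$ is also induced. With $\mathbf{Z}$ embedded
antidiagonally, put
\[
\G_1=(\G^{\scn}\times\T^{\scn})/\mathbf{Z},\qquad\wt{\G}=\G\times_{\G^{\ad}}\G_1,
\]
and let $p_0:\wt{\G}\to\G$ and $p_1:\wt{\G}\to\G_1$ be the projections. The kernel of $p_0$
is $\T^{\scn}$, so $p_0$ is surjective on $F$-points.

Let $d:\wt{\G}\to\D$ and $d_1:\G_1\to\D_1$ be the quotients by $\G^{\scn}$, and
$e:\D\to\D_1$ the induced map of tori. Then $\wt{\G}=\G_1\times_{\D_1}\D$, and
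$\Ker e\cong\Ker p_1$ is the center of $\G$. The map $e$ is the same for all inner forms of
$\G$. For $x\in\CX$ put
\[
L_x=G_{x,r^+}\times_{G^{\ad}}(G_1)_{x,r^+}\subseteq\wt{G}.
\]
\end{Emp}

\begin{Lem} \label{L:aux}
(a) The group $\G_1$ is weakly induced and has connected center.

(b) We have $p_0(L_x)=G_{x,r^+}$.

(c) The kernels of $d$ on $L_x$ and of $d_1$ on $(G_1)_{x,r^+}$ both equal
$G^{\scn}_{x,r^+}$. The images $A=d(L_x)$ and $A_1=d_1((G_1)_{x,r^+})$ depend neither on
$x$ nor on the inner form.
\end{Lem}

\begin{proof}
The center of $\G_1$ is $\T^{\scn}$. Assume first that $\G$ is quasi-split. The map
$(t,t')\mapsto(tt',t\bmod\mathbf{Z})$ identifies the maximal torus $\T_1$ of a Borel
subgroup of $\G_1$ with $\T^{\scn}\times\T^{\ad}$. This proves (a). It also shows, by
symmetry in $t$ and $t'$, that both $\T_1\to\T^{\ad}$ and $\T_1\to\D_1$ are split
surjections with kernel $\T^{\scn}$.

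The filtration of tori is functorial, and each of our Moy--Prasad groups is the product of
its torus part and of root group parts, the latter being the same for all the groups (see
\cite[Lemma A.10]{BKV}). Hence $(G_1)_{x,r^+}\to G^{\ad}_{x,r^+}$ and
$L_x\to G_{x,r^+}$ are surjective with kernel $T^{\scn}_{r^+}$, and the kernels in (c) are
as stated. The images in (c) are the images of the torus parts, so they do not depend on
$x$.

In general, apply this over a finite unramified extension $F'$ over which the inner
twisting between $\G$ and $\G^*$ is defined, and take Galois invariants. The groups
$\T^{\scn}(F')_{r^+}$ and $\G^{\scn}(F')_{x,r^+}$ have trivial $H^1$, being filtered by
vector spaces over the residue field with semilinear action. So the surjections remain
surjective. In particular, $A$ and $A_1$ are the Galois invariants of the corresponding
groups over $F'$, and these are the same for $\G$ and $\G^*$.
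\end{proof}

\begin{Lem} \label{L:twist}
For every smooth character $\theta$ of $D$ there are smooth characters
$\eta_1,\dots,\eta_n$ of $D_1$, independent of the inner form, with the following property.
Let $\pi_1$ be an irreducible representation of $G_1$ such that $\theta\otimes p_1^*\pi_1$
factors through $G$, and let $\pi$ be one of its irreducible constituents. Then $\pi$ has
depth $\leq r$ if and only if some $\pi_1\otimes\eta_i^{-1}$ has depth $\leq r$.
\end{Lem}

\begin{proof}
Since $e(A)$ is open in the compact group $A_1$, only finitely many characters $\eta$ of
$A_1$ satisfy $\theta\cdot(\eta\circ e)=1$ on $A$. Let the $\eta_i$ be extensions of these
characters to $D_1$.

The subgroup $p_1(\wt{G})\subseteq G_1$ is open, normal and of finite index. So
$\theta\otimes p_1^*\pi_1$ is a finite sum of $G^{\ad}$-conjugates of $\pi$, all of the
same depth. By Lemma \ref{L:aux}(b), this depth is $\leq r$ if and only if
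$\theta\otimes p_1^*\pi_1$ has a non-zero $L_x$-fixed vector for some $x$. By Lemma
\ref{L:aux}(c), the space of $G^{\scn}_{x,r^+}$-fixed vectors of $\pi_1$ decomposes under
$(G_1)_{x,r^+}$ according to characters $\eta$ of $A_1$. After the twist by $\theta$, the
group $L_x$ acts on the $\eta$-part through the character $\theta\cdot(\eta\circ e)$ of
$A$. The assertion follows.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:main}]
A function is unstable if and only if it matches $0$. So (a) follows from (b) and
\ref{E:stable}(a). For (b), by \ref{E:crit}(c) it suffices to show that $\Pi_r\Theta$ and
$\Pi_r\Theta^*$ correspond whenever $\Theta$ and $\Theta^*$ do. Correspondence is preserved
under translation by the common center. So we may assume that all representations occurring
in $\Theta$ and $\Theta^*$ have the same central character. Extend it from $(\Ker e)(F)$ to
a smooth character $\theta$ of $D$.

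The function $\theta^{-1}\cdot p_0^*\Theta$ descends to $p_1(\wt{G})=d_1^{-1}(e(D))$. Let
$\Theta_1$ be its extension by zero to $G_1$, and define $\Theta_1^*$ in the same way. Two
elements of $G_1$ or $G_1^*$ in the same stable class have the same image in $D_1$. If this
image lies in $e(D)$, then any lift of it to $D$ gives stably conjugate lifts of the two
elements. Therefore $\Theta_1$ and $\Theta_1^*$ are constant on stable classes and agree at
corresponding elements. In particular, each is proportional to the virtual character
induced from its restriction to the image of $p_1$. Thus they are corresponding virtual
characters, and Lemma \ref{L:twist} applies to all representations occurring in them.

Let $z_i\in Z_{G_1}$ be the projector to the representations $\pi_1$ such that
$\pi_1\otimes\eta_i^{-1}$ has depth $\leq r$, and put $z=1-\prod_i(1-z_i)$. Define $z_i^*$
and $z^*$ for $G_1^*$ likewise. Multiplication by $\eta_i$ preserves matching of functions.
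So by Proposition \ref{P:inner} and Lemma \ref{L:aux}(a), each pair $(z_i,z_i^*)$ is
compatible, and hence so is $(z,z^*)$. By \ref{E:crit}(b), $z\Theta_1$ and $z^*\Theta_1^*$
correspond. On the other hand, Lemma \ref{L:twist} gives
\[
p_0^*(\Pi_r\Theta)=\theta\cdot p_1^*(z\Theta_1),\qquad
p_0^*(\Pi_r\Theta^*)=\theta\cdot p_1^*(z^*\Theta_1^*).
\]
Stably conjugate strongly regular elements have stably conjugate lifts under $p_0$.
Therefore $\Pi_r\Theta$ and $\Pi_r\Theta^*$ correspond.
\end{proof}
\end{Emp}

\end{document}
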